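\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{rk}{Remark}
\newcommand\C{{\mathbb C}}
\newcommand\R{{\mathbb R}}
\newcommand\g{{\mathfrak g}}
\newcommand\h{{\mathfrak h}}
\newcommand\cc{{\mathfrak c}}
\newcommand\kk{{\mathfrak k}}
\newcommand\co{\mathfrak{co}}
\newcommand\op[1]{\mathop{\rm #1}\nolimits}

\begin{document}

\title{On conformal groups of singular sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Ferrand--Obata theorem for all sub-Riemannian manifolds of rank at least 3, with no assumption on the growth vector, and a Liouville theorem for their nilpotent models.
\end{abstract}

\maketitle

\section{The Problem and the Main Results}\label{S1}

Let $M$ be a connected manifold of dimension $m$, let $D\subset TM$ be a bracket-generating subbundle of rank $k$, and let $g$ be a positive definite metric on $D$. All objects are $C^\infty$. We assume throughout that $k\ge3$. The growth vector of $D$ may jump in an arbitrary way. A local diffeomorphism is \emph{conformal} if its differential preserves the distributions and restricts to similarities on them. The group $\op{Conf}(M)$ of conformal diffeomorphisms is \emph{essential} if it preserves no metric $e^\varphi g$.

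The problem of describing manifolds with essential conformal group goes back to Lichnerowicz. For $D=TM$ the answer, due to Ferrand and Obata \cite{LF,Ob,Fe}, is the round sphere and the Euclidean space. Schoen \cite{Sc} proved the analog for strictly pseudoconvex CR structures, and Frances \cite{Fr} for regular parabolic geometries of rank one. Conformal maps of Carnot groups were classified by Cowling and Ottazzi \cite{CO}. Conformal maps and isometries of equiregular manifolds were studied in \cite{CCLO,CL}. All these works require a constant growth vector. At a singular point there is no Cartan connection of the usual kind, and the conformally invariant energy behind the capacity method has singular coefficients. We know of no earlier Ferrand--Obata theorem that allows such points.

To state the answer, let $G$ be a simply connected free nilpotent Lie group with Lie algebra $\g$ generated by $e_1,\dots,e_k$. A \emph{model} is a quotient $N=H\backslash G$, where $H=\exp\h$ for a subalgebra $\h\subset[\g,\g]$. The left-invariant fields $e_i$ project to a frame $X_i$ of a distribution on $N$, and we declare this frame orthonormal. A model is \emph{self-similar} if $\h$ is conjugate to a graded subalgebra. Carnot groups are examples, and so is the nilpotent approximation $N_q$ of $M$ at any point $q$ \cite{Be}.

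\begin{theorem}\label{Th1}
The group $\op{Conf}(M)$ is essential if and only if one of the following holds:
\begin{enumerate}
\item $M$ is conformally diffeomorphic to its nilpotent approximation at some point;
\item $M$ is compact and, for some point $p$, $M\setminus\{p\}$ is conformally diffeomorphic to a model.
\end{enumerate}
In all other cases $\op{Conf}(M)$ acts properly.
\end{theorem}

Models are diffeomorphic to $\R^m$, so we obtain:

\begin{cor}
If a compact sub-Riemannian manifold of rank at least $3$ is not homeomorphic to a sphere, then its conformal group is compact.
\end{cor}

Case (2) contains more than the boundaries of rank one symmetric spaces, as Section \ref{S7} shows. These boundaries reappear as orbits.

\begin{theorem}\label{Th2}
In case {\rm(2)}, either $\op{Conf}(M)$ fixes $p$ and acts on the model by isometries, or the following holds. The point $p$ can be chosen so that the model is self-similar. The Lie algebra $\cc$ of conformal vector fields has a compact ideal $\kk$ such that $\cc/\kk$ is simple of real rank one. The sphere at infinity of the corresponding symmetric space is an orbit of $\cc$ in $M$.
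\end{theorem}

Both theorems rest on a rigidity property of models. A \emph{similarity} between models is a conformal diffeomorphism whose differential has a constant matrix with respect to the frames.

\begin{theorem}\label{Th3}
Every injective conformal map from a model into a model is a similarity, and in particular is surjective.
\end{theorem}

The method comes from Kruglikov's paper \cite{K} on CR dimension 1, that is, on conformal structures of rank 2. That paper describes models by towers of symmetry reductions along central fields. It also proves prolongation rigidity by confronting the radical with the grading element; see also \cite{MN,CO}. A singular model is not homogeneous, but it still has central fields, so the tower survives. We use it twice: to prove finite type at singular points, and as the induction behind Theorem \ref{Th3}. The argument with the radical gives Theorem \ref{Th2}. We pass from $M$ to models by rescaling, in the manner of Zalcman \cite{Z} and Bedford--Pinchuk \cite{BP}.

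Two questions remain open. We do not treat rank $2$, and we do not know whether the first alternative of Theorem \ref{Th2} occurs.

\section{Translations, symmetry reductions and blow-ups}\label{S2}

Write $\g=\g_1\oplus\dots\oplus\g_s$. Let $\delta_r$ be the dilations, and fix a Euclidean norm with orthogonal layers. Given a local orthonormal frame $X_1,\dots,X_k$ and $Y\in\g$, let $X_Y$ be the result of substituting the frame into the Lie polynomial $Y$. We write $X^I=X_{i_1}\cdots X_{i_j}$ and $|I|=j$.

After a conformal change we assume that $g$ is complete. Estimates on $M$ always concern points of a fixed compact set $K$, and $s$ is chosen so that the $X_Y$ span $TM$ within distance $1$ of $K$. Constants, including those implied by $\lesssim$ and $\asymp$, may depend on $K$.

Following \cite{NSW}, we measure a tangent vector $v$ at $x$ on the scale $r$ by
$$|v|_{x,r}=\min\{|Y|:X_{\delta_rY}(x)=v\}.$$
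Then
\begin{equation}\label{mono}
(r_2/r_1)|v|_{x,r_2}\le|v|_{x,r_1}\le(r_2/r_1)^s|v|_{x,r_2}\qquad(r_1\le r_2).
\end{equation}

Let $N=H\backslash G$ be a model with origin $o=H$, and put $|x|=d(o,x)$. The projection $G\to N$ maps balls onto balls, so closed balls are compact. Moving the origin or rescaling the frame gives again a model. Since $\h\subset[\g,\g]$, there is a projection $\pi:N\to\R^k$ with $X_i\pi_j=\delta_{ij}$, and
\begin{equation}\label{hor}
|d\pi(v)|\le r|v|_{x,r}.
\end{equation}

A \emph{translation} is a nonzero vector field $Z$ on $N$ that commutes with the frame. It is invariant under the right action of $G$. Hence its flow $\tau_t$ is left multiplication by $\exp tY$, for some $Y\notin\h$ normalizing $\h$. This flow is free and proper, and the value of $Z$ at $H\gamma$ is that of $X_{\op{Ad}(\gamma^{-1})Y}$.

We call $Z$ \emph{vertical} if $d\pi(Z)=0$, that is, $Y\in[\g,\g]$. In this case the \emph{symmetry reduction} $N/Z$ is the model of dimension $m-1$ given by $\h+\R Y$. Moreover
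\begin{equation}\label{vert}
|Z|_{x,r}\lesssim\sum_{i=2}^s(1+|x|)^{i-2}r^{-i},\qquad d(x,\tau_tx)=O(|t|^{1/2})\quad(t\to\infty).
\end{equation}
A nonzero iterated bracket $Z$ of the frame of maximal length $\nu$ is a translation, which we call \emph{central}. It is vertical if $m>k$, and
\begin{equation}\label{cent}
|Z|_{x,r}\lesssim r^{-\nu}\quad\text{for all }x,r.
\end{equation}

Models are the limits of $M$ under blow-up with a moving base point; compare \cite{NSW,Mo}. We need this in the following smooth form.

\begin{lemma}\label{blow}
Let $x_n\in P_n$ and $r_n>0$. Suppose that either all $P_n$ are $m$-dimensional models with the same $G$, or $P_n=M$, $x_n\in K$ and $r_n\to0$. Along a subsequence there are a model $N$ and embeddings $\Phi_n$ into $P_n$ of open sets exhausting $N$, such that $\Phi_n(o)=x_n$ and $\Phi_n^*(r_nX_i)\to X_i$ in $C^\infty_{\rm loc}$. The rescaled distances converge locally uniformly. For each $L$, the balls $B(x_n,Lr_n)$ eventually lie in the images of a fixed compact set. If $P_n=M$ and $x_n\equiv q$, then $N=N_q$.
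\end{lemma}

\begin{proof}
On $M$ we may assume that $x_n$ converges, and work in one chart. Put $X^n_Y=X_{\delta_{r_n}Y}$. Then
$$[X^n_Y,X^n_W]=X^n_{[Y,W]+\epsilon_n(Y,W)}.$$
Here $\epsilon_n=0$ for models. On $M$ we have $\epsilon_n=O(r_n)$ with all derivatives, because brackets of length $>s$ are combinations of those of length $\le s$.

The kernels $\h_n$ of $Y\mapsto X^n_Y(x_n)$ have codimension $m$ and subconverge to a subspace $\h$. By the displayed formula $\h$ is a subalgebra. It lies in $[\g,\g]$: on $M$, independence of the $X_i$ forces the $\g_1$-component of a unit vector of $\h_n$ to be $O(r_n)$. For $x_n\equiv q$ the limit $\h$ is graded and defines $N_q$.

Choose a Malcev basis $Y_1,\dots,Y_m$ modulo $\h$, so that $t\mapsto H\exp(t_1Y_1)\cdots\exp(t_mY_m)$ identifies $\R^m$ with $N$. Define $\Phi_n(t)$ by applying to $x_n$ the corresponding flows of the $X^n_{Y_j}$. The flow of $X_Y^n$ carries the vector $X^n_W$ to $X^n_{W(t)}$, where $\dot W=-[Y,W]-\epsilon_n(Y,W)$. Therefore the kernel of $Y\mapsto X^n_Y(\Phi_n(t))$ and suitable preimages of the vectors $\partial\Phi_n/\partial t_j$ converge, smoothly in $t$, to the same objects for $N$. There they are complementary. So on each compact set $\Phi_n$ is eventually a local diffeomorphism, and $\Phi_n^*X^n_Y\to X_Y$.

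Suppose $\Phi_n(t_n)=\Phi_n(t_n')$ with $t_n\to t$ and $t_n'\to t'$. The map $Y\mapsto t\exp Y$ is a surjective submersion $\g\to N$. Hence there are bounded $W_n$ such that the time one flow of $\Phi_n^*X^n_{W_n}$ sends $t_n$ to $t_n'$. The corresponding orbit of $X^n_{W_n}$ has period $1$, and so is stationary. For models this holds because $H$ is connected. On $M$ it holds because the field has Lipschitz constant $O(r_n)$, whereas a nonconstant orbit of period $1$ requires the constant to be at least $2\pi$ \cite{Y}. Thus $t_n=t_n'$.

The claims about distances follow by comparing horizontal curves with equal controls, since Chow's construction is stable under $C^1$-small perturbations.
\end{proof}

We will also use the standard point selection principle. Let $\sigma>0$ be continuous on a complete metric space, and let a point $x$ and a number $L>0$ be given. Then there is a point $z$ with
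\begin{equation}\label{pick}
d(x,z)\le2L\sigma(x),\qquad\sigma(z)\le\sigma(x),\qquad\sigma\ge\tfrac12\sigma(z)\ \text{ on }B(z,L\sigma(z)).
\end{equation}
Otherwise, moving repeatedly to a point where $\sigma$ is halved gives a Cauchy sequence with $\sigma\to0$. Only the ball of radius $3L\sigma(x)$ is involved.

\section{Finite type at singular points}\label{S3}

For an $\R^k$-valued function $u$ put
$$\mathcal K_{ij}u=X_iu_j+X_ju_i-\tfrac2k\delta_{ij}\sum_lX_lu_l.$$
Thus $\mathcal Ku=0$ means that the matrix $\nabla u=(X_iu_j)$ lies in $\co(k)$. The next lemma is close to Tanaka's finiteness criterion \cite{T}. We prove it along the tower.

\begin{lemma}\label{fin}
There is $d=d(k,s)$ such that on $G$, for $|I|=d$, we have identities $X^Iu_j=\sum P^{I}_{jpq}\mathcal K_{pq}u$, with $P^I_{jpq}\in U(\g)$ homogeneous of degree $d-1$.
\end{lemma}

\begin{proof}
For a stratified Lie algebra $\mathfrak n$ with $k$ generators, let $\mathcal M(\mathfrak n)$ be the quotient of $U(\mathfrak n_\C)^k$ by the left submodule generated by the $\mathcal K_{ij}$. This module is graded, so it suffices to show that it is finite-dimensional. For abelian $\mathfrak n$ it is dual to the space of polynomial conformal vector fields on $\R^k$, which is finite-dimensional as $k\ge3$.

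Otherwise take $Z\ne0$ in the last layer. By induction on dimension, $\mathcal M/Z\mathcal M=\mathcal M(\mathfrak n/\R Z)$ is finite-dimensional. Hence the graded module $\mathcal M$ is finitely generated over $\C[Z]$. On the finite-dimensional $\mathfrak n$-module $\mathcal M/(Z-1)\mathcal M$, the element $Z\in[\mathfrak n,\mathfrak n]$ acts as the identity and has trace zero. So this quotient vanishes. Thus $\mathcal M$ is a torsion $\C[Z]$-module, and is finite-dimensional.
\end{proof}

Consequently the solutions of $\mathcal Ku=0$ on connected open subsets of $G$ are polynomials. They form a finite-dimensional space, invariant under left translations and dilations. Solutions on connected open subsets of a model lift to $G$, and so extend to the whole model. For such a solution put
$$U_j(x,r)=r^{j-1}\sup\nolimits_{B(x,r)}|\nabla^ju|.$$
Equivalence of norms in finite dimension gives
\begin{equation}\label{poly}
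U_{j+1}(x,r)\lesssim U_j(x,r),\qquad U_j(x,Lr)\le C_LU_j(x,r).
\end{equation}

\begin{lemma}\label{join}
Let $u\not\equiv0$ solve $\mathcal Ku=0$ on a model. Then $\{u\ne0\}$ is connected. Let $\zeta(x,r)$ denote a point of the closed ball $\bar B(x,r)$ where $|u|$ is maximal. If $d(x,x')\le2r$ and $r\le r'\le2r$, then $\zeta(x,r)$ and $\zeta(x',r')$ are joined by a horizontal curve of length $\lesssim r$, all of whose points $z$ satisfy
\begin{equation}\label{gen}
|u(z)|\ge\kappa\sup\nolimits_{B(z,r)}|u|,\qquad\kappa=\kappa(k,s)>0.
\end{equation}
\end{lemma}

\begin{proof}
We may work on $G$. Suppose the algebraic set $\{u=0\}$ contains a piece of an analytic hypersurface $\{\phi=0\}$. By the bracket condition we may assume that $\nabla\phi\ne0$ on it. Write $u=\phi^lv$, with $v$ not identically zero on the hypersurface. Then $\nabla\phi\otimes v\in\co(k)$ there, but $\co(k)$ has no elements of rank one. So $\{u=0\}$ has codimension at least $2$, and its complement is connected.

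Normalize $x=e$, $r=1$ and $\sup_{B(e,1)}|u|=1$. By \eqref{poly}, $|u|$ is bounded below at both points. Hence the triples consisting of $u$ and the two points lie in a compact set. For each triple in that set, Chow's theorem gives a connecting horizontal curve in $\{u\ne0\}$. With short arcs added, this curve serves for all nearby triples.
\end{proof}

Now let $f$ be a conformal map from an open subset of $P$ to $P'$, where each of $P,P'$ is a model or $M$. Put $A=df|_D$ and let $\lambda$ be its norm. In frames, $df(X_i)=\sum A_{ij}X_j'$ with $A\in CO(k)$. Fix a metric connection on $D$; on a model, take the one that makes the frame parallel. Let $\nabla^jA$ be the iterated horizontal derivatives. With $\ell=d+s$ and $\mu=2\cdot\ell!$, define
$$\rho^\mu=\sum_{j=1}^\ell\bigl(|\nabla^jA|/\lambda\bigr)^{\mu/j}+\varepsilon_P+\varepsilon_{P'}\lambda^\mu,\qquad R=1/\rho,\qquad R'=\lambda R,$$
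where $\varepsilon_M=1$, and $\varepsilon_N=0$ for models. The numbers $R$ and $R'$ are the scales, in the source and in the target, on which $f$ is under control.

\begin{prop}\label{P1}
Suppose that $x$ and $f(x)$ lie in $K$ whenever they lie in $M$, and let $r\le R(x)$. The following hold with constants independent of $f$ and of the models.
\begin{enumerate}
\item $|\nabla^jA(x)|\le C_j\lambda(x)r^{-j}$ for all $j$.
\item For maps between models, $|df(v)|_{f(x),\lambda(x)r}\asymp|v|_{x,r}$.
\item $|\nabla R|\lesssim1$ where $R<\infty$. There is $c>0$ with the following property. If $\bar B(x,cr)$ lies in the domain, then $\lambda$ varies on it by a factor at most $2$, and its image contains $B(f(x),c\lambda(x)r/2)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\tilde X_W=f^*X'_W$. For a function $W$ with values in $\g_1\oplus\dots\oplus\g_{s-1}$ we have
$$[X_i,\tilde X_W]=\tilde X_{X_iW}+\sum_jA_{ij}\tilde X_{[e_j,W]}-\sum_j(\tilde X_WA_{ij})\tilde X_j.$$
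Induction on the length of brackets gives $X_Y=\tilde X_{TY}$, where the entries of $T\in\op{End}\g$ are universal polynomials in the $X^JA$ with $|J|<s$. The matrix $T$ is block triangular, and its diagonal is the automorphism of $\g$ induced by $A$. Rescale both frames so that $r=\lambda(x)=1$. Then $T^{\pm1}$ and their horizontal derivatives of order $\le d$ are bounded at $x$. This proves (2).

Choose coordinates $y^b$ on the target. On the source choose a coframe $\theta^1,\dots,\theta^m$ with $\theta^a(X_i)=\delta^a_i$. Put $V_b=f^*\partial_{y^b}$ and $v^a_b=\theta^a(V_b)$. Thus $v$ is the inverse Jacobian matrix, and $A$ is a smooth function of $(x,f,v)$. For any field $V=f^*V'$ we have
\begin{equation}\label{pull}
[X_i,V]=-\sum_j\bigl((VA)A^{-1}\bigr)_{ij}X_j+\sum_jA_{ij}f^*[X_j',V'],
\end{equation}
and $(VA)A^{-1}\in\co(k)$. Apply $\theta^a$ to \eqref{pull} with $V=V_b$. We find that $X_iv^a_b$ for $a>k$, and $\mathcal K_{ij}(v^1_b,\dots,v^k_b)$, are smooth functions of $(x,f,v)$. So is $X_if$.

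In the free associative algebra, the identities of Lemma \ref{fin} hold modulo terms of degree $d$ that contain a bracket of length $s+1$. On the source such a bracket is a combination of shorter ones. We obtain a complete system
\begin{equation}\label{sys}
X^Iv=\Psi_I\bigl(x,f,(X^Jv)_{|J|<d}\bigr),\qquad|I|=d.
\end{equation}
The smooth functions $\Psi_I$ can be chosen to depend continuously on the two frames in the $C^\infty$ topology.

The bounds on $T$ control $v^{\pm1}$ and $X^Jv$, $|J|<d$, at $x$. Differentiating \eqref{sys} then bounds all horizontal derivatives of $v$ at $x$, and hence all derivatives of $f$. These bounds are uniform, because every sequence of rescaled frames has a subsequence that converges in suitable charts. For models, and for scales tending to zero, this is Lemma \ref{blow}. In the remaining case ordinary charts of $M$ suffice, as the scales on $M$ are at most $1$. This proves (1).

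Taking $r=R(x)$ in (1) gives $|\nabla\rho|\lesssim\rho^2$. Also $|\nabla\log\lambda|\lesssim\rho$. Now (3) follows by lifting horizontal curves.
\end{proof}

The proof has three further consequences.

(a) \emph{Compactness.} Suppose that the source and target frames converge in charts. Let $f_n$ be conformal maps for which $f_n$, $\lambda_n^{\pm1}$ and $\rho_n$ are locally bounded after rescaling. Then a subsequence converges in $C^\infty_{\rm loc}$ to a conformal map. The limit is a local diffeomorphism, so it is injective if the $f_n$ are. If both sides are blown up as in Lemma \ref{blow}, the rescaled $\rho_n$ converge to the function $\rho$ of the limit. Local boundedness of $f_n$ and $\lambda_n^{\pm1}$ follows from that of $\rho_n$ once they are normalized at one point.

(b) \emph{Vanishing.} For a map between models with connected domain, either $\rho>0$ everywhere or $A$ is constant.

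(c) \emph{Removal of a point.} The components of a conformal vector field satisfy a linear system of the form \eqref{sys}. Suppose the field is defined on a punctured neighborhood. Gronwall's inequality along the integral curves of $\pm X_1$ bounds all its derivatives near the puncture. Hence the field extends smoothly.

\section{The tower of reductions and entire maps}\label{S4}

Let $F$ be a conformal map from a connected open subset of a model $N$ to a model $N'$. Let $Z'$ be a translation of $N'$, and put
$$V=F^*Z',\qquad u=d\pi(V),\qquad a=(VA)A^{-1}.$$
By \eqref{pull}, $[X_i,V]=-\sum a_{ij}X_j$. Hence $\nabla u=-a$ and $\mathcal Ku=0$. Proposition \ref{P1} gives
\begin{equation}\label{cmp}
|a(x)|\lesssim|V|_{x,r}\asymp|Z'|_{F(x),\lambda(x)r}\qquad(r\le R(x)).
\end{equation}
Along a horizontal curve with control $e=\sum c_ie_i$ we can write $V=X_Y$, where $\dot Y+[e,Y]=-\sum c_ia_{ij}e_j$. Therefore
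\begin{equation}\label{trans}
|V|_{x,r}\le C_L\bigl(|V|_{z,r}+\sup\nolimits_{B(x,Lr)}|a|\bigr)
\end{equation}
whenever $x$ and $z$ are joined in the domain by a horizontal curve of length $\le Lr$.

We call an injective conformal map $F:N\to N'$ with bounded $\rho$ a \emph{bubble}. A bubble is \emph{trivial} if $A$ is constant.

\begin{prop}\label{P2}
Every bubble is trivial.
\end{prop}

\begin{proof}
We use induction on $m$. For $m=k$ both models are $\R^k$, and the claim is Liouville's theorem. Let $m>k$, and consider the following statement.
\begin{itemize}
\item[$(L_j)$] A bubble of dimension $m$ is trivial if $\nabla^ju\equiv0$ for some vertical translation $Z'$.
\end{itemize}
We prove $(L_0)$, $(L_1)$, $(L_2)$, and then the proposition. Within each step, constants may depend on $F$ and $Z'$.

\smallskip
{\bf Step 1: $(L_0)$ holds.} If $u=0$, then $a=0$ and $V$ is a vertical translation. The map $F$ intertwines the flows of $V$ and $Z'$. So it descends to an injective conformal map $N/V\to N'/Z'$ with the same $A$. This is a bubble of dimension $m-1$, and the induction hypothesis applies.

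\smallskip
{\bf Step 2: if $(L_j)$ holds, $j\le2$, then for every nontrivial bubble and every vertical $Z'$}
\begin{equation}\label{Kj}
|V|_{x,R(x)}\lesssim U_j(x,R(x))\qquad(x\in N).
\end{equation}
Suppose not. Then there are points $x_n$ such that, with $R_n=R(x_n)$, $b_n=|V|_{x_n,R_n}$ and $\eta_n=U_j(x_n,R_n)$, we have $\eta_n=o(b_n)$. Apply \eqref{pick} to $\sigma=R$ with $L_n\to\infty$. We obtain points $z_n$ with $r_n=R(z_n)\le R_n$. Put $b_n'=|V|_{z_n,r_n}$.

Below, $C_n$ depends only on $L_n$. By \eqref{poly},
$$U_j(z_n,r_n)\le C_n(r_n/R_n)^{j-1}\eta_n.$$
By \eqref{trans} and \eqref{mono},
$$b_n\le C_n\bigl((r_n/R_n)b_n'+\eta_n\bigr)\quad(j=0,1),\qquad b_n\le C_n(b_n'+\eta_n)\quad(j=2).$$
For $j=2$ we used that $|a(z_n)|\lesssim b_n'$ and that $U_2$ controls the oscillation of $a$. Let $L_n$ grow so slowly that $C_n^2\eta_n=o(b_n)$. In all three cases we get $U_j(z_n,r_n)=o(b_n')$.

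Blow up the source at $(z_n,r_n)$ and the target at $(F(z_n),\lambda(z_n)r_n)$. The limit is a bubble with $\rho(o)=1$. By \eqref{cmp}, the fields $Z'/b_n'$ have norm $\asymp1$ at the origin, so they subconverge to a vertical translation. Its function $u$ is the limit of $u/(r_nb_n')$, and so satisfies $\nabla^ju\equiv0$. This contradicts $(L_j)$.

\smallskip
{\bf Step 3: $(L_1)$ and $(L_2)$ hold.} Let $j\in\{1,2\}$ and assume $(L_{j-1})$. Suppose $F$ is a nontrivial bubble with $\nabla^ju\equiv0$. Then $\nabla^{j-1}u$ is a nonzero constant. Normalize $F$ so that $R\ge1$.

The function $U_{j-1}(x,R(x))$ is bounded. By \eqref{Kj} and \eqref{cmp}, so is $|Z'|_{F(x),R'(x)}$. Since $Z'$ has no zeros, \eqref{mono} bounds $R'(x)$ from below as long as $F(x)$ stays in a compact set. By Proposition \ref{P1}(3) the image of $F$ is closed. Hence $F$ is surjective.

By \eqref{hor} for $j=1$, and by \eqref{cmp} for $j=2$, we have $|V|_{x,1}\gtrsim1$. So \eqref{cmp} and \eqref{vert} give
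$$\lambda(x)\lesssim(1+|F(x)|)^{1-2/s}.$$
Let $Z$ be a central translation of $N$. Put $W=F_*Z$ and $u'=d\pi'(W)$. Then $u'$ is a polynomial on $N'$. By \eqref{hor}, \eqref{cent} and Proposition \ref{P1}(2), $|u'(F(x))|\lesssim\lambda(x)$. A polynomial of sublinear growth is constant, so $W$ is a translation.

If $u'=0$, then $(L_0)$, applied with $W$ in place of $Z'$, shows that $F$ is trivial. So $u'\ne0$, and $\lambda\gtrsim1$. Therefore $F^{-1}$ is Lipschitz. It is also a bubble, since the chain rule gives $\rho_{F^{-1}}\circ F\lesssim\rho_F/\lambda$.

If $j=1$, the flow of $V$ moves a point by at least $|u||t|$ in time $t$. The flow of $Z'$ moves its image by $O(|t|^{1/2})$. This contradicts the Lipschitz bound for $F^{-1}$. If $j=2$, then $(L_1)$ applies to $F^{-1}$ and $Z$, and again $F$ is trivial.

\smallskip
{\bf Step 4: the general case.} Let $F$ be a nontrivial bubble, and let $Z'$ be central, of length $\nu$. By $(L_2)$, the function $\vartheta=U_2$ is positive. It is continuous in $r$, and $\vartheta(x,r)/r$ is nondecreasing. By Step 2, $|V|_{x,R(x)}\lesssim\vartheta(x,R(x))$.

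We claim that every pair $(z,r)$ satisfying \eqref{gen} has
\begin{equation}\label{good}
R(z)\gtrsim r,\qquad\lambda(z)r\lesssim\vartheta(z,r)^{-1/\nu}.
\end{equation}
Indeed, $\vartheta(z,r)\lesssim|u(z)|/r$ by \eqref{poly}. If $R=R(z)\le r$, then
$$\frac{|u(z)|}R\le|V|_{z,R}\lesssim\vartheta(z,R)\le\frac Rr\,\vartheta(z,r)\lesssim\frac{R\,|u(z)|}{r^2}.$$
This is the first inequality. The second follows from \eqref{hor}, \eqref{cmp} and \eqref{cent} on the scale $\min(R,r)\asymp r$.

By \eqref{good} and \eqref{poly}, the curves of Lemma \ref{join} have images of length $\lesssim\vartheta(x,r)^{-1/\nu}$. Sum over the scales $2^ir$. We find a point $y_\infty\in N'$, independent of $x$ and $r$, with
\begin{equation}\label{lim}
d\bigl(F(\zeta(x,r)),y_\infty\bigr)\lesssim\vartheta(x,r)^{-1/\nu}.
\end{equation}
Take $r=cR(x)$, so that $\lambda$ is comparable on $\bar B(x,r)$. Then \eqref{good} and \eqref{lim} give
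$$d(F(x),y_\infty)\lesssim\vartheta(x,R(x))^{-1/\nu}.$$

Suppose that $\vartheta(x,R(x))\to\infty$ as $x\to\infty$. Then $F(N)\cup\{y_\infty\}$ is compact. So $F(N)\setminus\{y_\infty\}$ is open and closed in the connected set $N'\setminus\{y_\infty\}$. This makes $N'$ compact, which is false.

Hence there are points $x_n\to\infty$ and a constant $b$ with $\vartheta(x_n,R(x_n))\le b$. Choose $r_n\ge R(x_n)$ with $\vartheta(x_n,r_n)=b$, and put $z_n=\zeta(x_n,r_n)$. By \eqref{lim} we may assume that $F(z_n)\to y$. The numbers $|V|_{x_n,r_n}$ and $|a(x_n)|$ are bounded, by \eqref{mono}, \eqref{cmp} and Step 2. By \eqref{trans}, so is $|V|_{z_n,r_n}$. Now \eqref{good} and \eqref{cmp} show that $\lambda(z_n)r_n$ is bounded below.

By Proposition \ref{P1}(3), $y\in F(B(z_n,r_n))$ for large $n$. As $F$ is injective, the single point $x_*=F^{-1}(y)$ lies in all the balls $B(x_n,2r_n)$. Hence $r_n\to\infty$, and \eqref{poly} gives $\vartheta(x_*,r_n)\lesssim b$. But $\vartheta(x_*,r)\to\infty$ as $r\to\infty$. This contradiction completes the proof.
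\end{proof}

\section{Distortion estimate and inversions}\label{S5}

The first consequence is an analog of Koebe's distortion theorem.

\begin{prop}\label{P3}
There is $\epsilon>0$ with the following property. Let $f:B(x,r)\to P'$ be an injective conformal map of a ball in $P$. If $P=M$, assume that $x\in K$ and $r\le\epsilon$. If $P'=M$, assume that the image meets $K$ and has diameter $\le\epsilon$. Then $R(x)\gtrsim r$.
\end{prop}

\begin{proof}
Otherwise there are maps $f_n$ as above with $\epsilon_n\to0$ and $L_n=r_n/(4R(x_n))\to\infty$. Choose $z_n$ by \eqref{pick} with $\sigma=R$. If $P=M$, then $R(z_n)\to0$. If $P'=M$, then $R'(z_n)\to0$ by Proposition \ref{P1}(3). Blowing up on these two scales gives a bubble with $\rho(o)=1$. This contradicts Proposition \ref{P2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th3}]
Present both models as quotients of the same $G$, and let $r\to\infty$ in Proposition \ref{P3}. Then $\rho=0$, so $A$ is constant. Surjectivity follows from Proposition \ref{P1}(3).
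\end{proof}

We also need maps with poles. A conformal diffeomorphism $F:N\setminus\{b\}\to N'\setminus\{b'\}$ is an \emph{inversion} if $F(x)\to\infty$ as $x\to b$, and $F(x)\to b'$ as $x\to\infty$.

Recall the following from \cite{BHK}. Let $\Omega$ be a locally compact, incomplete, rectifiably connected metric space, and let $\delta$ be the distance to its boundary. The space is \emph{uniform} if any two points $x_1,x_2$ are joined by a curve of length $\lesssim d(x_1,x_2)$ such that, at each of its points $z$, one of the two subarcs has length $\lesssim\delta(z)$. In that case the quasihyperbolic metric $ds/\delta$ is proper, geodesic and Gromov hyperbolic. Its geodesics have length $\lesssim$ the distance between their ends. Taking endpoints of rays identifies its Gromov boundary with $\partial\Omega$, together with the point $\infty$ if $\Omega$ is unbounded. See Theorems 2.10 and 3.6 and Proposition 3.12 there.

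\begin{prop}\label{P4}
Let $F:\Omega\to\Omega'$ be a conformal diffeomorphism between connected open subsets of models. If the metric $(1+\lambda)^2g$ is complete on $\Omega$, then $F$ is a similarity or an inversion.
\end{prop}

\begin{proof}
The hypothesis is symmetric in $F$ and $F^{-1}$. By Theorem \ref{Th3} we may assume that both domains have nonempty boundary. Let $\delta,\delta'$ be the distances to these boundaries. Proposition \ref{P3} gives $R\gtrsim\delta$, and Proposition \ref{P1}(3) gives $\lambda\delta\lesssim\delta'\circ F$. By symmetry $\lambda\delta\asymp\delta'\circ F$. So $F$ is bi-Lipschitz for the quasihyperbolic metrics.

Let $Z'$ be central, of length $\nu$, and let $V,u$ be as in Section \ref{S4}. Consider a shortest curve from a point of $\Omega$ to $\partial\Omega$, ending at $b$. Such points $b$ are dense in $\partial\Omega$. Suppose that $u(b)\ne0$ or that $u\equiv0$. Then $|V|_{x,\delta}\gtrsim1/\delta$ near the end of the curve. In the first case this follows from \eqref{hor}, and in the second from \eqref{trans} and \eqref{mono}. By \eqref{cmp} and \eqref{cent}, $\lambda\lesssim\delta^{1/\nu-1}$. The image curve then has finite length, contrary to completeness.

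Thus $u\not\equiv0$ and $u|_{\partial\Omega}=0$. By Lemma \ref{join}, $\Omega$ contains $\{u\ne0\}$. In particular $\Omega$ is dense and unbounded.

Next, $\Omega$ is uniform. By \eqref{poly}, condition \eqref{gen} implies $\delta(z)\gtrsim r$. Let $x_1,x_2\in\Omega$ and $r_0=d(x_1,x_2)$. If $r_0\le\delta(x_i)/2$ for some $i$, a shortest curve will do. Otherwise join $x_i$ to $\zeta(x_i,\delta(x_i)/2)$. Continue along the curves of Lemma \ref{join}, doubling the radius until it lies in $[r_0,2r_0)$. Finally join the two resulting points by the same lemma. The same construction applies to $\Omega'$.

Therefore $F$ induces a bijection $\partial\Omega\cup\{\infty\}\to\partial\Omega'\cup\{\infty\}$. A quasihyperbolic ray ending at a finite point has finite $g$-length. So does a bi-Lipschitz ray at bounded quasihyperbolic distance from it, because $\delta$ is comparable along the two. By completeness, no finite boundary point goes to a finite one. Hence each boundary consists of one point, and $F$ exchanges the two ends.
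\end{proof}

\begin{lemma}\label{pole}
Let $f_n:P\to M$ be injective conformal maps, where $P$ is a model or $M$. Let $x_n\in P$ satisfy $f_n(x_n)\in K$ and $R'(x_n)\to0$. If $P=M$, assume also that $x_n\in K$ and $R(x_n)\to0$. Then, along a subsequence, there are compact sets $B_n\subset P$ and $B_n'\subset M$ with $f_n(P\setminus B_n)\subset B_n'$ and $\op{diam}B_n'\to0$.
\end{lemma}

\begin{proof}
Put $\omega_n=1/R(x_n)+\lambda_n/R'(x_n)$. Apply \eqref{pick} to the complete metric $\omega_n^2g$ and the function $\sigma=\omega_nR$, for which $\sigma(x_n)=2$. Let $L_n\to\infty$ so slowly that $L_nR'(x_n)\to0$, and also $L_nR(x_n)\to0$ if $P=M$. We obtain points $z_n$ with $R(z_n)\le2R(x_n)$ and $R'(z_n)\le2R'(x_n)$.

Blow up at $z_n$ and $f_n(z_n)$ on the scales $R(z_n)$ and $R'(z_n)$. After rescaling, $\lambda_n(o)=\rho_n(o)=1$. There are constants $\alpha_n,\beta_n\ge0$ with sum $1$ such that
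$$\rho_n\le2(\alpha_n+\beta_n\lambda_n)$$
on the ball of radius $L_n$ for the metric $g_n=(\alpha_n+\beta_n\lambda_n)^2g$. In particular $\log\lambda_n$ is uniformly Lipschitz for $g_n$. So $f_n$, $\lambda_n^{\pm1}$ and $\rho_n$ are bounded on each $g_n$-ball of fixed radius.

Pass to a subsequence such that $\alpha_n\to\alpha$, $\beta_n\to\beta$, and the closed $g_n$-balls of each integer radius $L$ converge to a compact connected set $\Omega_L\subset N$. Each $\Omega_L$ lies in the interior of $\Omega_{L+1}$. On $\Omega=\bigcup\Omega_L$ the maps subconverge to an injective conformal map $F$. A curve from $o$ of length $<L$ for $(\alpha+\beta\lambda)^2g$ stays in $\Omega_{L+1}$. So this metric is complete, and hence so is $(1+\lambda)^2g$. Since $\rho(o)=1$, Proposition \ref{P4} shows that $F$ is an inversion.

Take a closed coordinate ball $B'$ centered at $b'$. Take a closed coordinate ball $B\subset N$ so large that $F^{-1}(\partial B')\subset\op{int}B$ and $F(\partial B)\subset\op{int}B'$. Let $B_n,B_n'$ be their images under the charts of Lemma \ref{blow}. For large $n$ the same inclusions hold for $f_n$. The image of the connected set $P\setminus\op{int}B_n$ thus meets $\op{int}B_n'$ and misses $\partial B_n'$. So it lies in $B_n'$.
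\end{proof}

\begin{cor}\label{one}
If $M$ is compact, every injective conformal map $F$ from a model $N$ to $M$ omits exactly one point.
\end{cor}

\begin{proof}
The open set $F(N)$ is not closed. Let $F(x_n)$ tend to a boundary point. Then $R'(x_n)\to0$ by Proposition \ref{P1}(3). By Lemma \ref{pole}, $F$ has a limit $p$ at infinity. Hence $F(N)\setminus\{p\}$ is open and closed in $M\setminus\{p\}$, and $F(N)=M\setminus\{p\}$.
\end{proof}

\section{Manifolds with essential conformal group}\label{S6}

Write $\Gamma=\op{Conf}(M)$. A fixed point $q$ of $f\in\Gamma$ is \emph{attracting} if $\lambda_f(q)<1$.

\begin{lemma}\label{basin}
The basin of an attracting fixed point $q$ is conformally diffeomorphic to $N_q$, with $q$ corresponding to the origin.
\end{lemma}

\begin{proof}
The map $f$ contracts a small ball $B_0$ around $q$. The basin is the increasing union of the sets $f^{-i}(B_0)$, so it is open and connected. By Proposition \ref{P3}, the functions $\rho_{f^j}$ are locally uniformly bounded on it. Blow up the target at $q$ on the scale $r_j=\lambda_f(q)^j$. The maps $f^j$ subconverge to an injective conformal map $F$ of the basin into $N_q$.

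By Proposition \ref{P1}(3), $f^j(B_0)\supset B(q,c_0r_j)$ for some $c_0>0$ and all $j$. Given $L$, choose $i$ with $c_0\lambda_f(q)^{-i}\ge L$. Then $f^j(f^{-i}\bar B_0)\supset B(q,Lr_j)$ for $j\ge i$. Since $f^{-i}\bar B_0$ is compact, $F$ is surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Th1}]
In case (1) a dilation has an attracting fixed point, so $\Gamma$ is essential. In case (2) a translation of the model extends to $M$ by consequence (c) of Proposition \ref{P1}. Its flow shrinks compact subsets of $M\setminus\{p\}$ to $p$, so $\Gamma$ is again essential.

For the converse, consider the following condition.
\begin{itemize}
\item[(B)] For every compact $K$, the numbers $\rho_f(x)$ with $f\in\Gamma$ and $x,f(x)\in K$ are bounded.
\end{itemize}

Assume (B). Let $\phi_j$ be a partition of unity with compact supports. For fixed $j$, the functions $(\phi_j\circ f)\lambda_f^2$ are locally bounded and locally Lipschitz, uniformly in $f\in\Gamma$. Hence, for sufficiently small $c_j>0$, the sum $\sum c_j\sup_ff^*(\phi_jg)$ is a continuous invariant metric conformal to $g$. The isometry group of a connected locally compact metric space is locally compact and acts properly \cite{DW}. By consequence (a), $\Gamma$ is a closed subgroup of this group, and the $C^0$ and $C^\infty$ topologies agree on it. So $\Gamma$ acts properly. With a right Haar measure and sufficiently small $c_j$, the sum $\sum c_j\int_\Gamma f^*(\phi_jg)\,df$ is a smooth invariant metric. Thus $\Gamma$ is inessential.

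Suppose that (B) fails and $M$ is compact. Take $f_n\in\Gamma$ with $\max\rho_{f_n}\to\infty$, the maximum being attained at $z_n$. If $R'(z_n)\to0$ along a subsequence, the blow-up is a nontrivial bubble, which is impossible. So $R'(z_n)\asymp1$. Blowing up only the source, we obtain an injective conformal map from a model to $M$. Corollary \ref{one} gives (2).

Suppose that (B) fails and $M$ is noncompact. For each compact $K$ we have
\begin{equation}\label{nc}
\rho_f(x)\lesssim1+\lambda_f(x)\qquad(f\in\Gamma,\ x,f(x)\in K).
\end{equation}
Otherwise both $R$ and $R'$ tend to zero along a sequence, and Lemma \ref{pole} makes $M=B_n\cup f_n^{-1}(B_n')$ compact. Hence $\lambda$ is unbounded for some $K$. Passing to inverses, we find $f_n\in\Gamma$ and $x_n\in K$ with $f_n(x_n)\to y$ and $\lambda_{f_n}(x_n)\to0$.

By \eqref{nc}, $\nabla\log\lambda_{f_n}$ is bounded on a given compact set as long as $\lambda_{f_n}\le1$ and the image stays near $y$. Integrating along horizontal curves shows that $\lambda_{f_n}\to0$ and $f_n\to y$ locally uniformly on $M$. So for large $n$ the map $f=f_n$ is a contraction of $\bar B(y,1)$ into itself, and has an attracting fixed point $q$. The same integration applies to the iterates $f^j$ and shows that the basin is all of $M$. Lemma \ref{basin} gives (1).
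\end{proof}

\begin{proof}[Proof of Theorem \ref{Th2}]
By Propositions \ref{P3} and \ref{P1}(3), if elements of $\Gamma$ converge to a constant locally uniformly on an open set, then $\lambda\to0$ locally uniformly there.

Assume that the first alternative fails. Then some element of $\Gamma$ has an attracting fixed point $q$. Indeed, if $\Gamma$ fixes $p$, it acts on the model by similarities, by Theorem \ref{Th3}, and one of them is a contraction. If $\gamma\in\Gamma$ moves $p$, let $\tau_t$ be the flow of a translation. Then $\gamma\tau_t\to\gamma(p)$ locally uniformly on $M\setminus\{p\}$, so $\gamma\tau_t$ contracts a ball around $\gamma(p)$ for large $t$.

By Lemma \ref{basin} and Corollary \ref{one}, after changing $p$ we have $M\setminus\{p\}\simeq N_q$. By consequence (c), $\cc$ is the algebra of conformal fields of $N_q$. It contains the generator $E$ of the dilations. Expanding dilations have $p$ as an attracting fixed point, with basin $M\setminus\{q\}$. Hence also $M\setminus\{q\}\simeq N_p$.

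A field $V\in\cc$ is determined by $V(q)$ and the polynomial $a=-\nabla\, d\pi(V)$. So $\cc$ is finite-dimensional, and $\op{ad}E$ defines a grading $\cc=\cc_-\oplus\cc_0\oplus\cc_+$. In degree $j$ the polynomial $a$ is homogeneous of degree $j$, and $V(q)=0$ unless $j<0$. Hence the nonzero elements of $\cc_-$ are the translations of $N_q$. They exist, and each vanishes only at $p$. Also $\cc_0=\R E\oplus\kk_0$ with $\kk_0\subset\mathfrak{so}(k)$. The flows of $\kk_0$ are induced by orthogonal automorphisms of $G$, so $\kk_0$ acts on $\cc$ with imaginary spectrum.

On $N_p$ the field $E$ generates contracting similarities that fix the origin. Comparing real parts of eigenvalues, we see that the nonzero elements of $\cc_+$ are the translations of $N_p$. Each of them vanishes only at $q$. The fields in $\cc_0$ vanish at both $p$ and $q$.

Let $\Lambda$ be the union of the $\cc$-orbits of $p$ and $q$. Both orbits have positive dimension. Let $\kk$ be the ideal of fields vanishing on $\Lambda$. It is graded, so it lies in $\cc_0$. Therefore it commutes with $\cc_-$, and so lies in $\kk_0$.

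Let $\mathfrak a$ be an abelian ideal of $\cc/\kk$; it is graded. Suppose it contains $Z\ne0$ of negative degree. The flows of $\mathfrak a$ on $\Lambda$ preserve the unique zero $p$ of $Z$. So $\mathfrak a$ vanishes at $p$ and, being an ideal, on the whole orbit of $p$. This is impossible for $Z$. Positive degrees are excluded in the same way. Finally, any ideal contained in degree $0$ vanishes at $p$ and $q$, hence on $\Lambda$. Thus $\cc/\kk$ is semisimple, and each of its simple ideals has a nontrivial grading.

The centralizer of $E$ is $\R E$ plus a subalgebra with imaginary spectrum. So there is only one simple ideal, and it has real rank one. The isotropy algebra at $q$ is its minimal parabolic subalgebra. Hence the orbit of $q$ covers the sphere at infinity. The field $E$ has two zeros on that sphere and only two on $M$, so the covering has one sheet.
\end{proof}

\section{Examples of compact models}\label{S7}

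We check that case (2) contains singular structures. The vector fields below go back to Greiner \cite{Gr}, and the underlying hypersurfaces are the ellipsoids familiar, for $n=1$, from \cite{BP}. For integers $n\ge2$ and $l\ge1$ let
$$N=\{(z,w)\in\C^n\times\C:\op{Im}w=|z|^{2l}\},\qquad D=TN\cap iTN,\qquad g=|dz|^2\big|_D.$$
This is a self-similar model of rank $2n$, with dilations $(z,w)\mapsto(rz,r^{2l}w)$. Its step is $2l$ on the line $z=0$ and $2$ elsewhere. The map
$$\iota(z,w)=(zw^{-1/l},-1/w)$$
is a CR diffeomorphism of $N\setminus\{0\}$. On $D$ we have $dw=2il|z|^{2l-2}\sum\bar z_jdz_j$, and
$$d(zw^{-1/l})=w^{-1/l}\Bigl(dz-\frac{z\,dw}{lw}\Bigr).$$
The expression in parentheses keeps the component of $dz$ orthogonal to $z$, and multiplies the component along $z$ by $\bar w/w$. So $\iota$ is an inversion, with $\lambda=|w|^{-1/l}$.

Gluing two copies of $N$ by $\iota$ gives a compact conformal sub-Riemannian manifold as in case (2). The dilations extend to it, so the second alternative of Theorem \ref{Th2} holds. For $l\ge2$ the singular set is a circle. This circle is the distinguished orbit, and $\cc/\kk=\mathfrak{sl}(2,\R)$. Different values of $l$ give inequivalent manifolds.

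\begin{rk}
For $n=1$ these manifolds have rank $2$, and $(z,w)\mapsto(z^l,w)$ is a branched conformal covering of the Heisenberg group. For $l\ge2$ some of the pulled back conformal fields have poles along $z=0$. So a complete system like \eqref{sys}, valid on all open subsets, does not exist at such points. This is why our proof needs $k\ge3$.
\end{rk}

\end{document}
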